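# Finite and $v$-adic multiple zeta values in positive characteristic: proof of the comparison conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsui constructed a surjection from the algebra of Thakur's multiple zeta values modulo $\zeta_A(q-1)$ onto a quotient of the algebra of finite multiple zeta values, and conjectured that it is an isomorphism. We prove this conjecture and Shi's dimension conjecture, and extend both to congruences modulo arbitrary prime powers. We also prove the Chang–Chen–Mishiba conjecture on $v$-adic multiple zeta values, at every finite place. Finally, we show that a nonzero linear combination of finite multiple zeta values vanishes only at a set of primes of density zero.

## 1. Introduction

Let $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$. A *prime* is a monic irreducible $v\in A$. An *index* is a possibly empty tuple $\mathbf s=(s_1,\dots,s_r)$ of positive integers. Its depth is $r$ and its weight is $|\mathbf s|=\sum s_i$. Put $L_0=1$ and $L_i=\prod_{j=1}^i(\theta-\theta^{q^j})$. For $d\ge1$ define
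$$
S(\mathbf s)_d=\sum_{\substack{a_i\in A\text{ monic}\\ d>\deg a_1>\dots>\deg a_r}}\frac1{a_1^{s_1}\cdots a_r^{s_r}},
\qquad
H(\mathbf s)_d=\sum_{d>d_1>\dots>d_r\ge0}\frac1{L_{d_1}^{s_1}\cdots L_{d_r}^{s_r}},
$$
with $S(\varnothing)=H(\varnothing)=1$. We consider three kinds of multiple zeta values.

* Thakur's values are $\zeta_A(\mathbf s)=\lim_d S(\mathbf s)_d\in K_\infty$.
* For $n\ge1$, let $\mathcal A_n$ be the $K$-algebra $\prod_vA/v^n\big/\bigoplus_vA/v^n$, and put $\zeta_{\mathcal A_n}(\mathbf s)=(S(\mathbf s)_{\deg v}\bmod v^n)_v$. For $n=1$ these are the finite multiple zeta values of [CM1, Sh].
* For a fixed prime $v$, Chang and Mishiba [CM3] defined $v$-adic values $\zeta_A(\mathbf s)_v$. See §4.2.

Write $\mathcal Z_\infty$, $\mathcal Z_{\mathcal A_n}$ and $\mathcal Z_v$ for their $K$-spans, which are $K$-algebras. An extra subscript $w$ denotes the span of the values of weight $w$. Put
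$$
\overline{\mathcal Z}=\mathcal Z_\infty/\zeta_A(q-1)\mathcal Z_\infty,\qquad
\mathfrak g_n=\zeta_{\mathcal A_n}(q)-L_1\zeta_{\mathcal A_n}(1,q-1),\qquad
P(X)=1-X-\dots-X^q .
$$

### Previously known results

Tsui [T1, Theorem 1.3] proved that $\zeta_A(\mathbf s)\mapsto\zeta_{\mathcal A_1}(\mathbf s)$ defines a surjective algebra homomorphism
$$\Phi_{\mathcal A}:\overline{\mathcal Z}\twoheadrightarrow\mathcal Z_{\mathcal A_1}/\mathfrak g_1\mathcal Z_{\mathcal A_1}.$$
His Kaneko–Zagier-type conjecture [T1, Conjecture 1.2] says that $\Phi_{\mathcal A}$ is injective. Shi [Sh, Conjecture 4.6.1] conjectured that $\dim_K\mathcal Z_{\mathcal A_1,w}$ is the coefficient of $X^w$ in $(1-X^{q-1})/P(X)$. Tsui proved the upper bound [T1, Theorem 4.3].

Chang, Chen and Mishiba [CCM1], building on [CM3], proved that $\zeta_A(\mathbf s)\mapsto\zeta_A(\mathbf s)_v$ defines a surjective algebra homomorphism
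$$\Phi_v:\overline{\mathcal Z}\twoheadrightarrow\mathcal Z_v,$$
and conjectured that it is injective [CCM1, Conjecture 5.4.1].

Tsui [T2] proved that $\mathcal Z_v$ is graded by weight and that its $\overline K$-linear relations come from $K$-linear ones. As recorded in [T2], Y.-T. Chen had proved this for $\deg v=1$, and Adam and Estienne obtained the general case independently. These results do not determine the relations within a weight. Matsuzuki [Ma] compared the transcendence degrees of $v$-adic and $\infty$-adic Carlitz multiple polylogarithms, for $\deg v=1$ and at points whose coordinates are all divisible by $v$.

The injectivity of both $\Phi_{\mathcal A}$ and $\Phi_v$ is Tsui's *unified comparison conjecture* [T1, Conjecture 4.5].

### New results

The following theorems hold for every prime power $q$.

**Theorem A.** *Let $n\ge1$.*

1. *The assignment $\zeta_A(\mathbf s)\mapsto\zeta_{\mathcal A_n}(\mathbf s)$ induces an isomorphism of $K$-algebras*
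$$\mathcal Z_\infty/\zeta_A(q-1)^n\mathcal Z_\infty\ \xrightarrow{\ \sim\ }\ \mathcal Z_{\mathcal A_n}/\mathfrak g_n\mathcal Z_{\mathcal A_n}.$$
2. *We have $\mathcal Z_{\mathcal A_n}=\bigoplus_w\mathcal Z_{\mathcal A_n,w}$ and*
$$\sum_{w\ge0}\dim_K\mathcal Z_{\mathcal A_n,w}\,X^w=\frac{1-X^{n(q-1)}}{P(X)}.$$

The case $n=1$ proves the Kaneko–Zagier-type conjecture and Shi's conjecture.

**Theorem B.** *For every prime $v$, the map $\Phi_v$ is an isomorphism. In particular,*
$$\sum_{w\ge0}\dim_K\mathcal Z_{v,w}\,X^w=\frac{(1-X^{q-1})(1-X^q)}{P(X)}.$$

Thus the unified comparison conjecture holds, and the relations among $v$-adic multiple zeta values do not depend on $v$. By the descent theorems of [C] and [T2], Theorem B also holds with coefficients in $\overline K$.

**Theorem C.** *Let $\xi=(\xi_v)_v$ be a nonzero element of $\mathcal Z_{\mathcal A_1}$. Among the primes of degree $d$, the proportion with $\xi_v=0$ tends to $0$ as $d\to\infty$. In particular, $\mathcal Z_{\mathcal A_1}$ is an integral domain.*

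One consequence is that Carlitz–Wieferich primes have density zero when $q>2$ (Corollary 5.2).

### Method

We treat all three algebras as quotients of one algebra of truncated sums. The known $\infty$-adic theory gives a basis of this algebra (§2). Two elementary independence criteria then determine the kernels of the finite and $v$-adic specializations (§3 and §4).

Several ideas have precedents. Propagating a relation by Frobenius and building an auxiliary linear form is modelled on [ABP]. Section 4 is a form of Mahler's method, which Denis [D] applied to Carlitz logarithms and Adam and Estienne applied to $v$-adic values. Lemma 4.4 is in the spirit of [CZ]. A comparison of $\infty$-adic and $v$-adic solutions of difference equations also underlies [Ma]. The use of powers of a module in §5 is the Siegel–Shidlovskii device.

## 2. The algebra of truncated sums

We work in the $K$-algebra of sequences $(m_d)_{d\ge1}$ in $K$, identifying two sequences that agree for all large $d$. We write $\lim m$ for the limit in $K_\infty$, when it exists. Let $\sigma$ be the shift, $(\sigma m)_d=m_{d+1}$. It is a $K$-algebra endomorphism. Define
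$$
y_d=\theta^{q^d},\qquad \ell_d=L_{d-1},\qquad \eta=H(q-1),\qquad g=H(q)-L_1H(1,q-1).
$$
Then $y$ is transcendental over $K$, and
$$
\sigma y=y^q,\qquad \sigma\ell=(\theta-y)\ell,\qquad
\eta=\frac{\theta-y}{L_1\ell^{q-1}},\qquad g=\ell^{-q}.\tag{1}
$$
The third identity says that $\eta_d=L_d/(L_1L_{d-1}^q)$. It follows by induction from $(\theta-\theta^{q^d})^q+L_1=\theta-\theta^{q^{d+1}}$. It implies
$$g_d=\sum_{0\le i<d}L_i^{-q}-\sum_{1\le i<d}L_{i-1}^{-q},$$
which is the fourth identity.

For $U\in\{S,H\}$, let $\mathcal H^U_w$ be the $K$-span of the sequences $U(\mathbf s)$ of weight $w$. It is zero for $w<0$. Let $\mathcal I^T$ consist of $\varnothing$ and the indices with all $s_i\le q$ and $s_r<q$. We quote three facts.

**(Q1)** [C, CCM2, IKLNP]. The algebra $\mathcal Z_\infty$ is graded by weight and has basis $\{\zeta_A(\mathbf s):\mathbf s\in\mathcal I^T\}$. Its Hilbert series is $(1-X^q)/P(X)$.

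**(Q2)** [Th1, Theorem 5.9.1], [Th2], [CCM2, Proposition 2.7]. If all $s_i\le q$, then $S(\mathbf s)=H(\mathbf s)$. For both choices of $U$ we have $\mathcal H_w^U\mathcal H^U_{w'}\subseteq\mathcal H^U_{w+w'}$.

**(Q3)** If $F\in\mathcal H^U_w$ and $\lim F=0$, then $F\in g\,\mathcal H^U_{w-q}$.

Fact (Q3) is established in the proof of [T1, Lemma 3.4], before reduction modulo $v$. Indeed, the $\infty$-adic relations of weight $w$ are spanned by explicit elements $\mathscr A(\mathbf s;m;\mathbf n)$, by [CCM2, §3] and [Mi, Proposition 2.3.2]. Tsui computes their truncations. These are zero if $\mathbf s\neq\varnothing$, and are $g$ times an element of $\mathcal H^U_{w-q}$ otherwise.

Fix $\mathcal B\subseteq\mathcal I^T$ such that the $\zeta_A(\mathbf b)$, $\mathbf b\in\mathcal B$, give a basis of $\overline{\mathcal Z}$. Then $\varnothing\in\mathcal B$. Since $\mathcal Z_\infty$ is a graded domain, the products $\zeta_A(q-1)^i\zeta_A(\mathbf b)$, with $i\geq 0$ and $\mathbf b\in\mathcal B$, form a basis of $\mathcal Z_\infty$. Hence
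$$
\sum_{\mathbf b\in\mathcal B}X^{|\mathbf b|}=\frac{(1-X^{q-1})(1-X^q)}{P(X)}.\tag{2}
$$
Put $\mathcal H_w=\mathcal H^H_w$, $\mathcal H=\sum_w\mathcal H_w$ and $\mathcal N=\mathcal H[\ell,\ell^{-1}]$. By (1), $y\in\mathcal N$ and $\eta\mathcal N=(y-\theta)\mathcal N$.

**Proposition 2.1.**

1. *We have $\mathcal H^S_w=\mathcal H_w$. A basis is given by the $\eta^ig^jH(\mathbf b)$ with $i,j\ge0$, $\mathbf b\in\mathcal B$ and $i(q-1)+jq+|\mathbf b|=w$. Moreover $\mathcal H=\bigoplus_w\mathcal H_w$, and $\lim$ induces $\mathcal H/g\mathcal H\cong\mathcal Z_\infty$.*
2. *The $\ell^j\eta^iH(\mathbf b)$, with $j\in\mathbb Z$, $i\ge0$ and $\mathbf b\in\mathcal B$, form a $K$-basis of $\mathcal N$. The $\ell^jH(\mathbf b)$ form a $K[y]$-basis.*
3. *If $0\ne m\in\mathcal N$, then $m_d\ne0$ for all large $d$.*

*Proof.* The monomials in part 1 lie in both $\mathcal H_w^S$ and $\mathcal H_w^H$, by (Q2). Given $F\in\mathcal H^U_w$, subtract a combination of the $\eta^iH(\mathbf b)$ of weight $w$ having the same limit. By (Q3), the remainder lies in $g\mathcal H^U_{w-q}$. By induction on $w$, the monomials span $\mathcal H_w^U$. As $g=\ell^{-q}$, the $\ell^j\eta^iH(\mathbf b)$ span $\mathcal N$.

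Write a nontrivial combination of the latter as $m=\sum_{j\le J}\ell^jF_j$. Here each $F_j$ is a combination of the $\eta^iH(\mathbf b)$, and the combination $F_J$ is nontrivial. Since $|\ell_d|_\infty\to\infty$, we have $\lim\ell^{-J}m=\lim F_J$. This is a nontrivial combination of the $\zeta_A(q-1)^i\zeta_A(\mathbf b)$, so it is nonzero. This proves part 3 and the $K$-linear independence.

The rest of part 1 follows from these bases and from $\lim g=0$. The assertion over $K[y]$ follows from $(\theta-y)^i\ell^j=L_1^i\ell^{j+i(q-1)}\eta^i$. ∎

Put $u(\mathbf s)=\ell^{|\mathbf s|}H(\mathbf s)$. Then
$$
\ell_d,\ u(\mathbf s)_d\in A,\qquad \deg\ell_d\le q^d,\qquad\deg u(\mathbf s)_d\le|\mathbf s|q^d.\tag{3}
$$
For $\mathbf s\ne\varnothing$, let $\mathbf s^-=(s_2,\dots,s_r)$. From $H(\mathbf s)_{d+1}=H(\mathbf s)_d+L_d^{-s_1}H(\mathbf s^-)_d$ we get
$$
\sigma u(\mathbf s)=(\theta-y)^{|\mathbf s|}u(\mathbf s)+(\theta-y)^{|\mathbf s^-|}u(\mathbf s^-).\tag{4}
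$$
Multiplying a monomial $\eta^ig^jH(\mathbf b)$ of weight $w$ by $\ell^w$ gives $L_1^{-i}(\theta-y)^iu(\mathbf b)$. Therefore
$$
u(\mathbf s)\in\sum_{\mathbf b\in\mathcal B,\ |\mathbf b|\le|\mathbf s|}K[y]\,u(\mathbf b).\tag{5}
$$

## 3. A zero estimate modulo primes, and Theorem A

A prime of degree $d$ does not divide $L_{d-1}$. So there are $K$-algebra homomorphisms
$$\rho_n:\mathcal N\to\mathcal A_n,\qquad m\mapsto(m_{\deg v}\bmod v^n)_v.$$
They satisfy $\rho_n(S(\mathbf s))=\zeta_{\mathcal A_n}(\mathbf s)$ and $\rho_n(g)=\mathfrak g_n$.

For a set $\Sigma$ of primes, put
$$\bar\delta(\Sigma)=\limsup_{d\to\infty}\ d\,q^{-d}\,\#\{v\in\Sigma:\deg v=d\}.$$
The number of primes of degree $d$ is asymptotic to $q^d/d$, so a cofinite set has $\bar\delta=1$.

Call a nonzero finitely generated $K[y]$-submodule $V\subseteq\mathcal N$ *admissible* if:

* it is generated by sequences whose $d$-th terms lie in $A$ and have degree $O(q^d)$;
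* $(y-\theta)^aV\subseteq K[y]\cdot\sigma V\subseteq V$ for some $a\ge0$.

Such a module is torsion-free by Proposition 2.1, hence free. A product of admissible modules is admissible.

For $W\ge0$, let $V_W$ be the $K[y]$-span of the $\ell^ju(\mathbf s)$ with $0\le j\le W$ and $|\mathbf s|\le W$. It is admissible by (1), (3) and (4), using induction on depth for the first inclusion. Every element of $\mathcal N$ lies in some $V_W$ after multiplication by a power of $\ell$.

**Proposition 3.1.** *Let $V$ be admissible of rank $r$. Let $m_1,\dots,m_h\in V$, with $h\ge1$, have $K$-linearly independent images in $V/(y-\theta)V$. Let $\Sigma$ be the set of primes $v$ such that $(m_i)_{\deg v}\equiv0\pmod v$ for all $i$. Then*
$$\bar\delta(\Sigma)\le1-h/r.$$

*Proof.* Choose a basis $\epsilon=(\epsilon_1,\dots,\epsilon_r)^{\mathsf T}$ of $V$. After scaling it by a nonzero element of $A$, there is a constant $C$ such that $(\epsilon_\nu)_d\in A$ and $\deg(\epsilon_\nu)_d\le Cq^d$ for all large $d$.

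Write $\sigma\epsilon=M(y)\epsilon$ with $M\in\operatorname{Mat}_r(K[y])$. By admissibility, $\det M$ divides a power of $y-\theta$. Write $m_i=\lambda_i(y)\epsilon$. By hypothesis, the rows $\lambda_i(\theta)\in K^r$ are linearly independent.

Fix $j\ge1$ and put $\pi=y^{q^j}-\theta$. This polynomial is irreducible in $K[y]$ by Eisenstein's criterion. We have
$$
\sigma^jm_i\equiv\lambda_i(\theta)\,M(y^{q^{j-1}})\cdots M(y^q)M(y)\,\epsilon\pmod{\pi V}.
$$
The matrix product is invertible over the field $K[y]/(\pi)$, because $\pi\nmid y^{q^a}-\theta$ for $a<j$. So the $K[y]$-span of the $\sigma^jm_i$ in $V/\pi V$ has $K$-dimension $hq^j$. The whole space $V/\pi V$ has $K$-dimension $rq^j$.

Let $D=\lfloor(1-h/r)q^j\rfloor$, so that $D<q^j$. The elements $y^a\epsilon_\nu$ with $0\le a\le D$ span a subspace of $V/\pi V$ of dimension $r(D+1)>(r-h)q^j$. The two subspaces therefore meet nontrivially. This gives
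$$
0\ne\mu=\sum_\nu\mu_\nu(y)\epsilon_\nu=\sum_ia_i(y)\,\sigma^jm_i+\pi m',\tag{6}
$$
with $\deg_y\mu_\nu\le D$, $a_i\in K[y]$ and $m'\in V$. After scaling, we may assume that $\mu_\nu,a_i\in A[y]$ and that $m'_d\in A$ for large $d$.

Consider the $d$-th term $(\mu)_d$ for large $d$. It lies in $A$, and it is nonzero by Proposition 2.1(3). Its degree is at most $(D+C)q^d+O(1)$.

Every prime of degree $d+j$ divides $\pi_d=\theta^{q^{d+j}}-\theta$. Also $(\sigma^jm_i)_d=(m_i)_{d+j}$. By (6), every $v\in\Sigma$ of degree $d+j$ divides $(\mu)_d$. Hence
$$
(d+j)\,\#\{v\in\Sigma:\deg v=d+j\}\le(D+C)q^d+O(1).
$$
Dividing by $q^{d+j}$ and letting $d\to\infty$ gives $\bar\delta(\Sigma)\le1-h/r+Cq^{-j}$. Since $C$ does not depend on $j$, we conclude by letting $j\to\infty$. ∎

**Corollary 3.2.** *If $V$ is admissible, then $V\cap\ker\rho_1=(y-\theta)V$. For every $n\ge1$ we have $\ker\rho_n=\eta^n\mathcal N$.*

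*Proof.* We have $\rho_1(y-\theta)=0$. If $m\in V\setminus(y-\theta)V$, Proposition 3.1 with $h=1$ shows that the zero set of $\rho_1(m)$ is not cofinite. This proves the first assertion.

Apply it to the modules $V_W$. As $\ell$ is a unit of $\mathcal N$, we obtain $\ker\rho_1=(y-\theta)\mathcal N=\eta\mathcal N$.

The polynomial $\theta^{q^d}-\theta$ is squarefree. So (1) shows that $\eta_{\deg v}$ has $v$-adic valuation exactly $1$ when $\deg v\ge2$. Thus, for $n\geq2$, we have $\rho_n(\eta m)=0$ if and only if $\rho_{n-1}(m)=0$. Since $\ker\rho_n\subseteq\ker\rho_1=\eta\mathcal N$, induction on $n$ finishes the proof. ∎

**Proof of Theorem A.** The bases of Proposition 2.1 show that $\mathcal H\cap\eta^n\mathcal N=\eta^n\mathcal H$. So $\rho_n$ induces an isomorphism
$$\mathcal H/\eta^n\mathcal H\cong\mathcal Z_{\mathcal A_n},$$
under which the image of $\mathcal H_w$ is $\mathcal Z_{\mathcal A_n,w}$. The left side is graded, with basis $\eta^ig^jH(\mathbf b)$ for $0\le i<n$, $j\geq0$ and $\mathbf b\in\mathcal B$. Together with (2), this proves part 2.

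Since also $\mathcal H/g\mathcal H\cong\mathcal Z_\infty$, both algebras in part 1 are identified with $\mathcal H/(g,\eta^n)$. The class of $S(\mathbf s)$ corresponds to that of $\zeta_A(\mathbf s)$ in one and to that of $\zeta_{\mathcal A_n}(\mathbf s)$ in the other. ∎

## 4. The $v$-adic values, and Theorem B

Fix a prime $v$ of degree $e$ and put $Q=q^e$. Let $\omega\in\mathbb F_Q\subset K_v$ be the root of $v$ congruent to $\theta$. Put $x=\theta-\omega$ and $k=\mathbb F_Q(x)=K(\omega)$. Then $K_v=\mathbb F_Q((x))$. Write $\operatorname{ord}$ for the $x$-adic valuation.

In this section, sequences take values in $K_v$ and are indexed by the **large multiples $d$ of $e$**. The sequences of §2 are restricted to these $d$. Let $\phi$ be the shift $d\mapsto d+e$. A sequence fixed by $\phi$ is a constant. Put $z=y-\omega$, so that $z_d=x^{q^d}$. Then
$$
\phi z=z^Q,\qquad\phi\ell=\Pi\ell,\qquad\text{where }\ \Pi=\prod_{i=0}^{e-1}(\theta-y^{q^i})\in k[z],\quad\Pi|_{z=0}=v .
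$$

### 4.1. Expansions and constant terms

Let $\mathcal O\subset K_v[[z]]$ be the ring of series with positive radius of convergence, and let $\mathcal K=\mathcal O[1/z]$ be its fraction field. We regard $f\in\mathcal K$ as the sequence $(f(z_d))_d$.

If $f$ has lowest term $\alpha z^a$, then for large $d$
$$
\operatorname{ord}(f\ell^j)_d=aq^d+j(d/e-1)+\operatorname{ord}\alpha.\tag{7}
$$
Nonzero terms with different $j$ therefore have different valuations for large $d$. So the sum $\sum_{j\in\mathbb Z}\mathcal K\ell^j$ is direct. Define the *constant term* by $\operatorname{CT}(\sum_jf_j\ell^j)=f_0$. This map is $\mathcal K$-linear and commutes with $\phi$.

Put $\mathcal J=\bigoplus_{j\ge1}\mathcal O\ell^{-j}$ and $\mathcal E=K_v\oplus\mathcal J$. Then $\mathcal E$ is a ring, and $\operatorname{CT}:\mathcal E\to K_v$ is a ring homomorphism. By (7), an element of $\mathcal J$ either tends to $0$ in $K_v$ or is unbounded. Hence:

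$$\text{if } m\in\mathcal E\text{ converges in }K_v,\text{ then its limit is }\operatorname{CT}(m).\tag{8}$$

For functions $U,U'$ on indices with values in a commutative ring, define
$$(U*U')(\mathbf s)=\sum_{\mathbf s=\mathbf s'\mathbf s''}U(\mathbf s')U'(\mathbf s''),$$
where the sum is over all ways of writing $\mathbf s$ as a concatenation. The functions with $U(\varnothing)=1$ form a group under $*$. The inverse is
$$U^{-1}(\mathbf s)=\sum(-1)^aU(\mathbf s_1)\cdots U(\mathbf s_a),$$
summed over the decompositions $\mathbf s=\mathbf s_1\cdots\mathbf s_a$ into nonempty indices.

**Lemma 4.1.** *There are $f_{\mathbf s}\in\mathcal O\cap k[[z]]$ and $c(\mathbf s)\in K_v$, with $f_\varnothing=c(\varnothing)=1$, such that*
$$H=F*c,\qquad\text{where }F(\mathbf s)=\ell^{-|\mathbf s|}f_{\mathbf s}.$$
*Consequently $\mathcal H\subseteq\mathcal E$, $\operatorname{CT}H(\mathbf s)=c(\mathbf s)$ and $\operatorname{CT}u(\mathbf s)=f_{\mathbf s}$.*

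*Proof.* Splitting the range of summation at $d$ gives $\phi H=T*H$, where
$$T(\mathbf s)_d=\sum_{d+e>d_1>\dots>d_r\ge d}\ \prod_iL_{d_i}^{-s_i}.$$
We have $L_{d+i}=\ell_d\prod_{j=0}^i(\theta-y_d^{q^j})$. So $T(\mathbf s)=\ell^{-|\mathbf s|}t_{\mathbf s}$, where $t_{\mathbf s}\in k(z)$ is regular at $z=0$ and $t_\varnothing=1$.

We construct the $f_{\mathbf s}$ by induction on depth so that $\phi F=T*F$. For $\mathbf s\ne\varnothing$, this equation reads
$$
f_{\mathbf s}(z)=a(z)f_{\mathbf s}(z^Q)+b(z),\qquad a=\Pi^{-|\mathbf s|},\quad b=-\sum_{\mathbf s=\mathbf s'\mathbf s'',\ \mathbf s'\ne\varnothing}t_{\mathbf s'}f_{\mathbf s''}.
$$
Here $a,b\in\mathcal O\cap k[[z]]$ and $a(0)=v^{-|\mathbf s|}\ne1$. Put $\kappa=b(0)/(1-a(0))$ and $\tilde b=b+(a-1)\kappa$, so that $\tilde b(0)=0$. Then
$$
f_{\mathbf s}=\kappa+\sum_{i\ge0}a(z)a(z^Q)\cdots a(z^{Q^{i-1}})\,\tilde b(z^{Q^i})
$$
is a solution in $k[[z]]$. On a disc of sufficiently small radius $\varrho<1$, the $i$-th term has Gauss norm at most $C^{i+1}\varrho^{Q^i}$ for some constant $C$. So $f_{\mathbf s}\in\mathcal O$.

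Finally, $c=F^{-1}*H$ satisfies $\phi c=(T*F)^{-1}*(T*H)=c$. So its values are constants. ∎

### 4.2. The constant terms are the Chang–Mishiba values

We recall the definitions from [CM2, §4], [CM3, §6.1] and [CCM1, §2], in the cases we need.

For a nonempty index $(s_1,\dots,s_r)$, put $w_m=s_m+\dots+s_r$. Divide vectors and matrices into blocks of sizes $w_1,\dots,w_r$.

* Let $N$ be block diagonal, each block having ones on the superdiagonal and zeros elsewhere.
* Let $E$ have the entry $(-1)^{m-l}$ in the lower left corner of block $(l,m)$ for $l\le m$, and zeros elsewhere.
* Let $\mathbf v$ be the column vector with $(-1)^{r-l}$ in the last place of block $l$ for each $l$, and zeros elsewhere.

Let $G$ be the $t$-module given by $[t]=\theta I+N+E\tau$, where $\tau$ raises coordinates to the $q$-th power. Its logarithm $\log_G=I+\cdots$ is the power series in $\tau$ with $\log_G\circ[t]=(\theta I+N)\log_G$.

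There is a nonzero $a\in\mathbb F_q[t]$ with $[a]\mathbf v\equiv0\pmod v$. The series $\log_G([a]\mathbf v)$ then converges $v$-adically, and by definition
$$
\operatorname{Li}^\star_{(s_r,\dots,s_1)}(\mathbf 1)_v=\frac{(-1)^{r-1}}{a(\theta)}\cdot\big(w_1\text{-th coordinate of }\log_G([a]\mathbf v)\big).
$$
If all $s_i\le q$, the Anderson–Thakur polynomials and gamma factors in the definition of $\zeta_A(\mathbf s)_v$ equal $1$. The definition then becomes
$$
\zeta_A(\mathbf s)_v=\sum_{\mathbf s'}(-1)^{\operatorname{dep}\mathbf s-\operatorname{dep}\mathbf s'}\operatorname{Li}^\star_{\mathbf s'}(\mathbf 1)_v,\tag{9}
$$
where $\mathbf s'$ runs over the indices obtained from $\mathbf s$ by replacing some commas by plus signs.

**Lemma 4.2.** *If all $s_i\le q$, then $c(\mathbf s)=\zeta_A(\mathbf s)_v$.*

*Proof.* Define $H^\star(\mathbf s)_d$ like $H(\mathbf s)_d$, but summing over $d>d_1\ge\dots\ge d_r\ge0$. Then $H^\star(\mathbf s)\in\mathcal H$. By inclusion–exclusion, $H(\mathbf s)$ is the same signed sum of the $H^\star(\mathbf s')$ as in (9). So it suffices to prove, for every nonempty index, that
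$$\operatorname{CT}H^\star(s_r,\dots,s_1)=\operatorname{Li}^\star_{(s_r,\dots,s_1)}(\mathbf 1)_v.$$

Let $\beta_i$ be the $w_1$-th row of the coefficient of $\tau^i$ in $\log_G$. The $w_1$-th row of $N$ is zero. So the functional equation gives
$$
\beta_0N=0,\qquad\beta_i\big((\theta-\theta^{q^i})I-N\big)=\beta_{i-1}E\quad(i\ge1).\tag{10}
$$
The row $\beta_iE$ is supported on the first places of the blocks. Call these entries $h_{i,1},\dots,h_{i,r}$, and put $h_{i,0}=0$. By the shape of $E$, the last entry of block $m$ of $\beta_i$ is $h_{i,m}+h_{i,m-1}$. Thus (10) gives, for $1\le m\le r$,
$$
h_{0,m}=(-1)^{m-1},\qquad h_{i,m}+h_{i,m-1}=\frac{h_{i-1,m}}{(\theta-\theta^{q^i})^{w_m}}\quad(i\ge1).
$$
Induction on $i$ and $m$ now yields (compare [CM2, §3])
$$
h_{i,m}=(-1)^{m-1}L_i^{-w_m}H^\star(s_{m-1},\dots,s_1)_{i+1}.\tag{11}
$$

For a column vector $\mathbf x$ over $A$, put $\Lambda(\mathbf x)_d=\sum_{i<d}\beta_i\,\tau^i\mathbf x$. Since $\beta_i\mathbf v=h_{i,r}$, equation (11) gives
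$$\Lambda(\mathbf v)=(-1)^{r-1}H^\star(s_r,\dots,s_1).$$
By (10),
$$\Lambda([t]\mathbf x)_d-\theta\Lambda(\mathbf x)_d=\beta_{d-1}E\,\tau^d\mathbf x .$$
As sequences in $d$, the entries of $\tau^d\mathbf x$ lie in $\mathbb F_q[y]\subset\mathcal O$. Those of $\beta_{d-1}E$ lie in $\mathcal J$, by (11) and Lemma 4.1. So the right side lies in $\mathcal J$.

Iterating, we obtain $\Lambda([a]\mathbf v)-a(\theta)\Lambda(\mathbf v)\in\mathcal J$. Thus $\Lambda([a]\mathbf v)$ lies in $\mathcal E$ and has constant term $a(\theta)\operatorname{CT}\Lambda(\mathbf v)$. It also converges to the $w_1$-th coordinate of $\log_G([a]\mathbf v)$. The claim follows from (8). ∎

### 4.3. Independence of the series

**Lemma 4.3.** *The series $f_{\mathbf b}$, $\mathbf b\in\mathcal B$, are linearly independent over $k(z)$.*

*Proof.* First, the restricted sequences $\ell^jH(\mathbf b)$ are linearly independent over $k(z)=k(y)$. To see this, clear denominators in a relation and expand its coefficients in a $K$-basis of $k$. Each component is an element of $\mathcal N$ vanishing at all large multiples of $e$. By parts 2 and 3 of Proposition 2.1, all its coefficients vanish.

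Next, (4) and (5) give
$$
\phi u(\mathbf b)\in\Pi^{|\mathbf b|}u(\mathbf b)+\sum_{\mathbf b'\in\mathcal B,\ |\mathbf b'|<|\mathbf b|}K[y]\,u(\mathbf b').\tag{12}
$$
Order $\mathcal B$ by increasing weight, and arbitrarily within each weight. Suppose there is a relation $\sum_{\mathbf b\le\mathbf b_0}a_{\mathbf b}f_{\mathbf b}=0$ over $k(z)$ with $a_{\mathbf b_0}=1$. Take $\mathbf b_0$ minimal. Since $f_\varnothing=1$, we have $w=|\mathbf b_0|>0$.

Put $m=\sum a_{\mathbf b}u(\mathbf b)$, so that $\operatorname{CT}m=0$. Then $\phi m-\Pi^wm$ also has constant term zero. By (12), it is a $k(z)$-combination of the $u(\mathbf b)$ with $\mathbf b<\mathbf b_0$. By minimality, all its coefficients vanish, so $\phi m=\Pi^wm$.

Thus $\ell^{-w}m$ is a $\phi$-invariant sequence in $k$, that is, a constant $\kappa\in k$. We obtain
$$\sum_{\mathbf b\le\mathbf b_0}a_{\mathbf b}\,\ell^{|\mathbf b|}H(\mathbf b)-\kappa\,\ell^wH(\varnothing)=0 .$$
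The coefficient of $\ell^wH(\mathbf b_0)$ in this relation is $1$. This contradicts the first paragraph. ∎

### 4.4. From series to values

**Lemma 4.4.** *Let $f_1,\dots,f_r\in\mathcal O\cap k[[z]]$ be linearly independent over $k(z)$, and let $C$ be a positive integer. For all sufficiently large integers $m$, there is no nontrivial relation*
$$\sum_i\lambda_if_i(x^m)=0\qquad\text{with }\lambda_i\in\mathbb F_Q[x],\ \ \deg\lambda_i<Cm.$$

*Proof.* We first fix data independent of $m$. List the series $z^af_i$, for $0\le a<C$, as $\psi_\nu=\sum_j\psi_{\nu j}z^j$. They are linearly independent over $k$. Choose:

* $J$ such that the matrix $(\psi_{\nu j})_{\nu,\,j<J}$ has linearly independent rows;
* a nonzero $D\in\mathbb F_Q[x]$ and an integer $b\geq1$ such that, for $j\le J$, every $D\psi_{\nu j}$ is a polynomial of degree at most $b$;
* $B>0$ such that $\operatorname{ord}\psi_{\nu j}\ge-B(j+1)$ for all $\nu,j$, which is possible by convergence.

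Suppose a relation exists for some $m\ge B(J+2)$. Expanding each $\lambda_i$ in base $x^m$ turns it into $\sum_\nu\mu_\nu\psi_\nu(x^m)=0$, with $\mu_\nu\in\mathbb F_Q[x]$ of degree less than $m$. Put $E_j=D\sum_\nu\mu_\nu\psi_{\nu j}$, so that
$$\sum_{j\ge0}E_jx^{mj}=0.$$
For $j\le J$, the element $E_j$ is a polynomial of degree less than $m+b$. For $j>J$, we have $\operatorname{ord}(E_jx^{mj})\ge mj-B(j+1)\ge mJ$.

It follows that, for $0\le i\le J$, the polynomial $\sum_{j<i}E_jx^{mj}$ is divisible by $x^{mi}$. Write it as $x^{mi}p_i$. Comparing degrees gives $\deg p_i<b$. Subtracting consecutive sums gives
$$E_j=x^mp_{j+1}-p_j\qquad(0\le j<J).$$

Apply a fixed right inverse of the matrix $(D\psi_{\nu j})_{\nu,\,j<J}$. It expresses each $\mu_\nu$ as a fixed $k$-linear combination of the $x^mp_{j+1}-p_j$. Therefore $\lambda_i=R_i(x^m)$, where the nonzero tuple $(R_i)\in k[z]^r$ depends only on $(p_0,\dots,p_J)$.

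Since $\mathbb F_Q$ is finite, $(R_i)$ lies in a finite set independent of $m$. So $x^m$ is a zero of one of finitely many nonzero convergent series $\sum_iR_if_i$. None of these has a zero in a sufficiently small punctured disc about $0$. Hence $m$ is bounded. ∎

**Proof of Theorem B.** Fix $W\ge0$. Let $\mathbf b_1,\dots,\mathbf b_r$ be the elements of $\mathcal B$ of weight at most $W$. Put
$$\mathcal C=\operatorname{CT}\Big(\sum_{w\le W}\mathcal H_w\Big)\subset K_v.$$
By (1), both $\eta$ and $g$ lie in $\mathcal J$. By Proposition 2.1(1) and Lemma 4.2, the space $\mathcal C$ is therefore spanned over $K$ by $\zeta_A(\mathbf b_1)_v,\dots,\zeta_A(\mathbf b_r)_v$. It suffices to show that $\dim_K\mathcal C=r$.

The map $\operatorname{CT}$ is multiplicative on $\mathcal H$. So the formula for the convolution inverse shows that $c^{-1}(\mathbf s)\in\mathcal C$ whenever $|\mathbf s|\le W$. Choose a $K$-basis $\gamma_1,\dots,\gamma_{r'}$ of $\mathcal C$ whose $A$-span contains these finitely many elements.

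From $F=H*c^{-1}$ we get
$$f_{\mathbf b}=\sum_{\mathbf b=\mathbf s'\mathbf s''}\ell^{|\mathbf s''|}u(\mathbf s')\,c^{-1}(\mathbf s'').$$
By (3), for every large multiple $d$ of $e$ we can therefore write
$$f_{\mathbf b_i}(x^{q^d})=\sum_{j=1}^{r'}M_{ij}\gamma_j,\qquad M_{ij}\in A,\quad\deg M_{ij}\le Wq^d.$$

Suppose $r'<r$. Cramer's rule gives a nonzero row $\lambda\in A^r$ with $\lambda M=0$ and $\deg\lambda_i\le r'Wq^d$. Then $\sum_i\lambda_if_{\mathbf b_i}(x^{q^d})=0$. As $d$ is arbitrarily large, this contradicts Lemmas 4.3 and 4.4.

So $r'=r$ for every $W$, and $\Phi_v$ is injective. The dimension formula is (2). ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *The ring $\rho_1(\mathcal N)\cong\mathcal N/\eta\mathcal N$ is an integral domain.*

*Proof.* Represent a nonzero class by a $K$-combination of the $\ell^jH(\mathbf b)$. After multiplying by a power of the unit $\ell$, we may assume that the largest $j$ occurring is $0$. The representative then lies in $\mathcal H[\ell^{-1}]$, and its $\infty$-adic limit has nonzero image in $\overline{\mathcal Z}$.

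Let $m,m'$ be two such representatives, and suppose $mm'\in\eta\mathcal N$. Proposition 2.1 gives $\eta\mathcal N\cap\mathcal H[\ell^{-1}]=\eta\mathcal H[\ell^{-1}]$. So $(\lim m)(\lim m')$ vanishes in $\overline{\mathcal Z}$. This is impossible, because Theorem B embeds $\overline{\mathcal Z}$ in the field $K_v$. ∎

**Proof of Theorem C.** Lift $\xi$ to $\mathcal H$ and multiply by a power of $\ell$. This gives an element $m$ of some $V=V_W$ such that $\rho_1(m)\ne0$ has the same zero set $\Sigma$ as $\xi$, up to finitely many primes.

For $\nu\geq1$, the product module $V^\nu$ is admissible. Let $r_\nu$ be its rank and let $\epsilon_1,\dots,\epsilon_{r_\nu}$ be a basis. By Corollary 3.2, the $\rho_1(\epsilon_i)$ are linearly independent over $K$. By Lemma 5.1, so are the $\rho_1(m\epsilon_i)$.

Hence the elements $m\epsilon_i\in V^{\nu+1}$ are linearly independent modulo $(y-\theta)V^{\nu+1}$. Their reductions vanish at all but finitely many primes of $\Sigma$. Proposition 3.1 gives
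$$\bar\delta(\Sigma)\le1-\frac{r_\nu}{r_{\nu+1}}\qquad\text{for all }\nu\ge1.$$

If $\bar\delta(\Sigma)>0$, this forces $r_\nu$ to grow exponentially. But $V^\nu$ is generated by the monomials of degree $\nu$ in a basis of $V$, so $r_\nu\le(\nu+1)^{r_1}$. Therefore $\bar\delta(\Sigma)=0$. ∎

Let $\mathsf C$ be the Carlitz module, given by $\mathsf C_\theta=\theta+\tau$. Following Thakur [Th3], a prime $v$ is *Carlitz–Wieferich* if $\mathsf C_v(1)\equiv1\pmod{v^2}$.

**Corollary 5.2.** *If $q>2$, the proportion of Carlitz–Wieferich primes among the primes of degree $d$ tends to $0$.*

*Proof.* We recall Thakur's criterion. Write $\mathsf C_v=\tau^d+\sum_{i<d}a_i\tau^i$, where $d=\deg v$ and $v\mid a_i$. The Carlitz logarithm $\log_{\mathsf C}=\sum_iL_i^{-1}\tau^i$ satisfies $\log_{\mathsf C}\circ\,\mathsf C_v=v\log_{\mathsf C}$. Comparing coefficients gives $a_i\equiv v/L_i\pmod{v^2}$ for $i<d$. Hence
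$$\mathsf C_v(1)-1\equiv v\,H(1)_d\pmod{v^2}.$$
So the Carlitz–Wieferich primes form the zero set of $\zeta_{\mathcal A_1}(1)$. For $q>2$, Theorem A gives $\dim_K\mathcal Z_{\mathcal A_1,1}=1$, so $\zeta_{\mathcal A_1}(1)\neq0$. Now apply Theorem C. ∎
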